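\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\sA}{\mathscr A}
\newcommand{\sP}{\mathscr P}
\newcommand{\sB}{\mathscr B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Sobolev inequalities for Kolmogorov's operator]{Sharp Sobolev inequalities and optimal rates of convergence for Kolmogorov's operator}
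\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Sobolev inequality with best constant for Kolmogorov's operator $\Delta_v+v\cdot\nabla_x$ in $\R^{2n}$, and find all its extremals. Only the gradient in $v$ appears. The missing derivatives are replaced by the least acceleration that keeps a density in a steady state. The extremals are generated by $(1+|v|^2+|x|^2)^{-(3n-2)/2}$, and the inequality is the endpoint of a family of sharp Gagliardo-Nirenberg inequalities. Their time-dependent form has two consequences. For linear and nonlinear kinetic Fokker-Planck equations it gives, for every value of the friction, the best rate of entropy decay that holds uniformly over all $1$-convex potentials. For the equation $\p_tf+v\cdot\nabla_xf=\Delta_vf^m$, with $1-\frac1{3n}\le m<1+\frac1n$, it gives the optimal rate of convergence to the self-similar solution.
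\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Sobolev inequality is most informative when its best constant and its extremals are known. The model is the theorem of Aubin \cite{Au} and Talenti \cite{Ta}: for $n\ge3$ the quotient $\|F\|_{2n/(n-2)}/\|\nabla F\|_2$ is maximised by $(1+|x|^2)^{-(n-2)/2}$. Del Pino and Dolbeault \cite{DD} placed this result at the end of a family of sharp Gagliardo-Nirenberg inequalities. That family governs the rate at which solutions of $\p_tf=\Delta f^m$, $m\ge1-\frac1n$, approach the Barenblatt solution; see also \cite{CT}, \cite{Ot}. For degenerate operators explicit results of this kind are rare. The best known ones, due to Jerison and Lee \cite{JL} and to Frank and Lieb \cite{FL}, concern a symmetric operator with a large conformal group.

This paper is about the non-symmetric operator
\[
\sA=\Delta_v+v\cdot\nabla_x,\qquad X=(v,x)\in\R^n\times\R^n,\quad n\ge1,
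\]
which was introduced by Kolmogorov \cite{Kol} and is the prototype of H\"ormander's hypoelliptic operators with drift \cite{Ho}. Garofalo and Tralli \cite{GT} proved Hardy-Littlewood-Sobolev and Sobolev inequalities for a class containing $\sA$, whose intrinsic dimension is $4n$. As they point out, the carr\'e du champ $|\nabla_vf|^2$ does not see the drift, and they use the nonlocal operator $(-\sA)^{1/2}$ in place of a gradient. Later work on these Sobolev spaces and their relatives includes \cite{GTiso}, \cite{PP}, \cite{AN} and \cite{Ny}. These works do not identify best constants or extremals.

We measure the drift differently. For a probability density $f$ on $\R^{2n}$ we define the \emph{drift energy}
\begin{equation}\label{drift}
\cD(f)=\inf\Big\{\int|a|^2f\,dX\ \Big|\ v\cdot\nabla_xf+\dv_v(af)=0\Big\}.
\end{equation}
This is the least mean square acceleration that keeps a gas with distribution $f$ in a steady state. By duality, $\cD(f)^{1/2}$ is the norm of $v\cdot\nabla_xf$ as a functional on test functions normed by $(\int|\nabla_v\psi|^2f)^{1/2}$. It is thus a weighted form of the $H^{-1}_v$ norm customary in kinetic theory. It is also attached to the semigroup of $\sA$: a formal integration by parts identifies $\int|\nabla_v\sqrt f|^2+\frac14\cD(f)$ with the functional $\sup_{u>0}\int(-\sA u/u)f$ of Donsker and Varadhan \cite{DV}.

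Our first main result, Theorem \ref{T:sob}, states that with $q=\frac{6n}{3n-2}$
\begin{equation}\label{sob}
\|F\|_q\le S_n\,\|\nabla_vF\|_2\ \cD\big(F^q/\|F\|_q^q\big)^{1/6},
\end{equation}
where
\begin{equation}\label{Sn}
S_n=\frac1{3n-2}\Big(\frac{4n-2}n\Big)^{2/3}\Big(\frac{\Gamma(3n)}{\pi^n\Gamma(2n)}\Big)^{1/(3n)}.
\end{equation}
Equality holds only for the functions $c\,(1+\lambda_1|v|^2+\lambda_2|x-x_0|^2)^{-(3n-2)/2}$. The number $3n$ is the homogeneous dimension of the dilations $(v,x)\mapsto(\lambda v,\lambda^2x)$, which preserve accelerations. The inequality is the case $m=1-\frac1{3n}$ of the family in Theorem \ref{T:GN}. The dimension $4n$ reappears at $m=1$, in a sharp logarithmic Sobolev inequality.

The paper is organised as follows. Section \ref{S:prel} attaches to a density two length scales, one in velocity and one in position. Section \ref{S:key} contains the key estimates. The central one, Theorem \ref{T:key}, bounds from below the second time derivative of a transport functional along every weak solution of a controlled kinetic equation. Section \ref{S:sob} proves the sharp inequalities.

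In Section \ref{S:decay} we turn to the equation
\begin{equation}\label{kfp}
\p_tf+v\cdot\nabla_xf-\nabla V\cdot\nabla_vf=\gamma\dv_v(\nabla_vf^m+vf),
\end{equation}
with $\nabla^2V\ge I_n$, $\gamma>0$ and $m\ge1-\frac1{3n}$. Our second main result, Theorem \ref{T:decay}, shows that the relative entropy is at most $Ce^{-\omega t}$ times its initial value, where
\begin{equation}\label{omega}
\omega=\begin{cases}2\gamma/3,&\gamma\le3/\sqrt2,\\ \gamma-\sqrt{\gamma^2-4},&\gamma\ge3/\sqrt2.\end{cases}
\end{equation}
The constant $C$ depends only on $\gamma$. In particular it is independent of the dimension and of any upper bound for $\nabla^2V$. For no $\gamma$ can the rate be improved uniformly in $V$.

Section \ref{S:nonlinear} treats the nonlinear Kolmogorov equation
\begin{equation}\label{nk}
\p_tf+v\cdot\nabla_xf=\Delta_vf^m.
\end{equation}
Our third main result, Theorem \ref{T:rate}, says that for $1-\frac1{3n}\le m<1+\frac1n$ solutions approach the self-similar one in $L^1$ like $t^{-\alpha}$, with $\alpha=\frac{1-n(m-1)}{2+2n(m-1)}$, and that $\alpha$ is optimal. As in the Euclidean theory, the Sobolev exponent is exactly the point below which this statement fails. Theorem \ref{T:unique} adds the uniqueness of the fundamental solution.

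We end with the closest earlier work. Proving sharp Sobolev inequalities by mass transport is the method of Cordero-Erausquin, Nazaret and Villani \cite{CNV}. Testing a momentum equation with a convex potential is the mechanism of Serre's compensated integrability \cite{Se}. The second derivative of the Wasserstein distance was used for damped Euler equations by Carrillo, Choi and Tse \cite{CCT}. For the linear equation \eqref{kfp}, Lu \cite{Lu} recently used the Brenier map of the position marginal as a hypocoercive corrector, and obtained a rate of the right order for convex potentials; see also the space-time logarithmic Sobolev inequality of Li and Lu \cite{LL}. We use the same corrector. For quadratic $V$ and $m=1$ the optimal rates are due to Arnold and Erb \cite{AE}. The rate \eqref{omega} and the shape of our Lyapunov functionals are familiar from the ordinary differential equation $\ddot z+\gamma\dot z+\nabla V(z)=0$, see \cite{ADR}. The self-similar solution of \eqref{nk} was found by Brigati, Carlier and Dolbeault \cite{BCD}, who also studied convergence to it. To our knowledge the sharp inequalities, the exact rate \eqref{omega} for non-quadratic potentials, and the optimal rate for \eqref{nk} are new.

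Two questions remain open. We do not determine the best constants in the linear inequalities of \cite{GT}. Our method also does not reach operators that need more than one commutator with the drift.

\subsection{Notation}
We write $\sP$ for the set of probability densities on $\R^{2n}$ with finite second moment. Integrals without a differential are taken over $\R^{2n}$. Throughout the paper
\[
m\ge m_*:=1-\frac1{3n},\qquad \nu=n(m-1)\ge-\frac13,\qquad \kappa=\frac{2\nu}{2+\nu}\ge-\frac25,\qquad k=1+\frac\kappa n .
\]
Thus $\frac1\kappa=\frac1\nu+\frac12$ when $m\ne1$. We set
\[
E(f)=\int f^m,\qquad K(f)=\int|v|^2f,\qquad J(f)=\Big(\frac{2m}{2m-1}\Big)^2\int|\nabla_vf^{m-1/2}|^2=\int\frac{|\nabla_vf^m|^2}f .
\]
The entropy is $U(f)=E(f)/(m-1)$ if $m\ne1$, and $U(f)=\int f\log f$ if $m=1$. The same symbols are used for functions of $v$ alone. If $m<1$, H\"older's inequality bounds $E$ on $\sP$ in terms of the second moment, because $m>\frac n{n+1}$.

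\section{Preliminaries}\label{S:prel}

\subsection{Barenblatt profiles}
Let $\Theta(z)=\big(\frac{m-1}mz\big)_+^{1/(m-1)}$ if $m\ne1$, and $\Theta(z)=e^z$ if $m=1$. For $m<1$ only $z<0$ is used. Then $(\Theta^m)'=\Theta$. For $\rho>0$ let $G_\rho(v)=\Theta(c-|v|^2/2)$, with $c$ fixed by $\int G_\rho\,dv=\rho$. Scaling and the identity $\nabla G_\rho^m=-vG_\rho$ give
\[
p(\rho):=E(G_\rho)=c_{n,m}\,\rho^k,\qquad J(G_\rho)=K(G_\rho)=np(\rho).
\]
By convexity, $G_\rho$ minimises $U+\frac12K$ among nonnegative functions of integral $\rho$.

Let $h\ge0$ on $\R^n$ have integral $\rho>0$, finite second moment and finite entropy. Its \emph{width} is the number $\mu>0$ for which $h$ has the same entropy as $G_{\rho,\mu}=\mu^{-n}G_\rho(\cdot/\mu)$. Hence $E(h)=p(\rho)\mu^{-\nu}$, and for $m=1$ we have $U(h)=U(G_\rho)-n\rho\log\mu$. We also put
\[
u=\frac1\rho\int vh\,dv,\qquad \Pi=\int(v-u)\otimes(v-u)\,h\,dv .
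\]

\begin{lemma}\label{L:slice}
\emph{(i)} $J(h)\ge np(\rho)\mu^{-2-2\nu}$, with equality only for the translates of $G_{\rho,\mu}$. This holds for every $m\ge1-\frac2{5n}$.

\emph{(ii)} $(\det\Pi)^{1/n}\ge p(\rho)\mu^2$.
\end{lemma}

\begin{proof}
Part (i) says that Barenblatt profiles are the only minimisers of $J$ at given mass and entropy. This is the sharp Gagliardo-Nirenberg inequality for $h^{m-1/2}$, see \cite{DD} for $n\ge2$ and \cite{SN} for $n=1$. For $m=1$ it is Stam's inequality, see \cite{Ca}.

Both sides of (ii) are invariant under translations and linear maps of determinant one, and they scale alike under dilations that preserve the mass. We may therefore assume that $u=0$ and $\Pi=p(\rho)I_n$. Then $K(h)=K(G_\rho)$, so $U(h)\ge U(G_\rho)$. This means $\mu\le1$.
\end{proof}

\subsection{Equilibria in phase space}
Fix $V\in C^2(\R^n)$ with $I_n\le\nabla^2V\le LI_n$ for some $L$. The upper bound serves only to make integrals converge and flows exist. Let
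\[
g(v,x)=\Theta\big(c-\tfrac12|v|^2-V(x)\big),
\]
with $c$ chosen so that $\int g=1$. Since $3n>n+1$, we have $g\in\sP$. If $\rho_*=\int g\,dv$, then $g(\cdot,x)=G_{\rho_*(x)}$ and
\begin{equation}\label{equil}
\nabla p(\rho_*)=-\rho_*\nabla V,\qquad N:=n\int p(\rho_*)\,dx=nE(g)=K(g)=J(g).
\end{equation}
When $V=|x|^2/2$, the density $\rho_*$ is a dilate of a Barenblatt profile with exponent $k$, and $\int|x|^2\rho_*\,dx=N$.

\subsection{Two length scales}
Let $f\in\sP$. Applying the definitions above to $f(\cdot,x)$ gives functions $\rho$, $u$, $\Pi$ and, if $U(f)<\infty$, a function $\mu$. The last three are defined a.e.\ on $\{\rho>0\}$.

We recall the theorems of Brenier and McCann, see \cite[Chapters 2 and 4]{Vi} and \cite{Mc}. There is a convex function $\phi$ whose gradient $T=\nabla\phi$ pushes $\rho$ forward to $\rho_*$. The coupling it defines is the unique maximiser of the correlation $\int x\cdot y\,d\pi$ among couplings of $\rho$ and $\rho_*$. At $\rho$-a.e.\ point, $\phi$ has an Alexandrov Hessian $S>0$, and
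\[
\det S=s^n,\qquad\text{where}\quad s:=\big(\rho/\rho_*(T)\big)^{1/n}.
\]
The gradient of the Legendre transform $\phi^*$ inverts $T$, and the Alexandrov Hessian of $\phi^*$ at $T(x)$ is $S(x)^{-1}$. The Alexandrov Hessian of a convex function is dominated by its distributional Hessian.

The functions $\mu$ and $s$ are our two length scales. We define
\[
d\sigma=np(\rho)\,dx,\qquad R(f)=n\int(\det\Pi)^{1/n}s\,dx,\qquad
\Lambda=\begin{cases}(\mu^{-\nu}-s^{-\kappa})/\nu,&m\ne1,\\ \log(s/\mu),&m=1.\end{cases}
\]

\begin{lemma}\label{L:dict}
If $f\in\sP$ has finite entropy, then
\begin{gather}
nE(f)=\int\mu^{-\nu}d\sigma,\qquad N=\int s^{-\kappa}d\sigma,\qquad U(f)-U(g)=\int\Lambda\,d\sigma,\label{d1}\\
J(f)\ge\int\mu^{-2-2\nu}d\sigma,\qquad R(f)\ge\int s\mu^2d\sigma,\qquad K(f)\ge\int\mu^2d\sigma+\int|u|^2\rho\,dx,\label{d2}\\
\int\nabla V(T)\cdot(x-T)\rho\,dx\ge\int s^{-\kappa-1}d\sigma-N.\label{d3}
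\end{gather}
\end{lemma}

\begin{proof}
The first identity in \eqref{d1} follows from the definition of $\mu$. Since $nk=n+\kappa$, we have $p(\rho)s^{-\kappa}=p(\rho_*(T))s^n$, and the change of variables $y=T(x)$ gives the second. For $m\ne1$ the third follows from these two. For $m=1$ it follows by integrating in $x$ the identity
\[
\int f\log f\,dv-n\rho\log(s/\mu)=\rho\log\rho_*(T)-\tfrac n2\rho\log(2\pi e).
\]
The inequalities \eqref{d2} come from Lemma \ref{L:slice}.

By \eqref{equil}, the left side of \eqref{d3} equals $-\int\nabla p(\rho_*)\cdot(\nabla\phi^*-y)\,dy$. The function $(p(\rho_*)-\ve)_+$ has compact support in the convex open set $\{\rho_*>0\}$, where $\phi^*$ is finite. Integrate by parts against it and let $\ve\to0$. With the Alexandrov Laplacian, this gives the lower bound $\int p(\rho_*)\Delta\phi^*dy-N$. Finally $\Delta\phi^*(T)\ge n/s$, and we change variables back.
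\end{proof}

\section{The key estimates}\label{S:key}

We begin with the algebra that selects the exponent $m_*$.

\begin{lemma}\label{L:alg}
For $\nu\ge-\frac13$ and all $\mu,s>0$,
\begin{align}
\Lambda+3\mu^{-\nu}&\le\tfrac32\mu^{-2-2\nu}+s\mu^2+\tfrac12s^{-\kappa},\label{a1}\\
2\mu^{-\nu}+s^{-\kappa}&\le\mu^{-2-2\nu}+s\mu^2+s^{-\kappa-1},\label{a2}\\
\tfrac32s^{-\kappa}&\le\Lambda+\tfrac12\mu^2+s^{-\kappa-1}.\label{a3}
\end{align}
\end{lemma}

\begin{proof}
By continuity we may take $\nu\ne0$. Put $z_1=\mu^{-2-2\nu}$, $z_2=s\mu^2$ and $z_3=s^{-\kappa-1}$. We have
\begin{equation}\label{mono}
z_1^{3/2}\,z_2\,(s^{-\kappa})^{1/\kappa}\,(\mu^{-\nu})^{-(3+1/\nu)}=1.
\end{equation}
The four exponents $\frac32$, $1$, $\frac1\kappa$, $-(3+\frac1\nu)$ add up to zero. Exactly one of them is negative: the last if $\nu>0$, and the third if $-\frac13\le\nu<0$. The weighted arithmetic-geometric mean inequality therefore gives
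\[
\tfrac32z_1+z_2+\tfrac1\kappa s^{-\kappa}-\big(3+\tfrac1\nu\big)\mu^{-\nu}\ge0,
\]
which is \eqref{a1}.

Next let $(\theta_1,\theta_2,\theta_3)=(1,1+\nu,1+3\nu)/(3+4\nu)$. These numbers are nonnegative and have sum one. Using $\kappa(2+\nu)=2\nu$ one finds
\[
s^{-\kappa}=\prod_iz_i^{\theta_i},\qquad \mu^{-\nu}=\prod_iz_i^{(1-\theta_i)/2}.
\]
Bounding both geometric means by arithmetic ones proves \eqref{a2}.

The right side of \eqref{a3} minus the left side is
\[
\Big[\frac{\mu^2-1}2-\frac{\mu^{-\nu}-1}{-\nu}\Big]+s^{-\kappa}\Big[\frac{s^\kappa-1}\kappa-\frac{s^{-1}-1}{-1}\Big].
\]
Both brackets are nonnegative, because $z\mapsto(b^z-1)/z$ is nondecreasing for each $b>0$.
\end{proof}

The drift enters through the next two results. The first concerns steady states, and retains what we need for the cases of equality.

\begin{proposition}\label{P:steady}
Let $f\in\sP$, $\int|a|^2f<\infty$, and $v\cdot\nabla_xf+\dv_v(af)=0$ in distributions. Then
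\[
R(f)+\int(Su\cdot u)\rho\,dx\le-\int a\cdot T f.
\]
\end{proposition}

\begin{proof}
For large $l$ let $\phi_l(x)=\sup_{|y|\le l}(x\cdot y-\phi^*(y))$. This function is convex and $l$-Lipschitz. It agrees with $\phi$ near each point where $\phi$ is differentiable and $|\nabla\phi|<l$. In particular $|\nabla\phi_l|\le|T|$ a.e.\ on $\{\rho>0\}$. Let $\varphi$ be a mollification of $\phi_l$. Since $f\in\sP$, a cutoff argument allows the test function $v\cdot\nabla\varphi(x)$, and we obtain
\[
\int\tr\big((\Pi+\rho u\otimes u)\nabla^2\varphi\big)dx=-\int a\cdot\nabla\varphi\,f .
\]
As the mollification is removed, the nonnegative matrices $\nabla^2\varphi$ converge a.e.\ to the Alexandrov Hessian of $\phi_l$. We then let $l\to\infty$. Fatou's lemma on the left and dominated convergence on the right give
\[
\int\tr\big((\Pi+\rho u\otimes u)S\big)dx\le-\int a\cdot Tf.
\]
It remains to use $\tr(\Pi S)\ge n(\det\Pi)^{1/n}s$.
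\end{proof}

We call $(f,a)$ an \emph{admissible curve} on a time interval if the following hold. The map $t\mapsto f_t\in\sP$ is continuous in $L^1$, its second moment is locally bounded, $\int|a|^2f$ is locally integrable in time, and
\begin{equation}\label{control}
\p_tf+v\cdot\nabla_xf+\dv_v(af)=0
\end{equation}
in distributions. Objects attached to $f_t$ now depend on $t$.

\begin{theorem}\label{T:key}
Along an admissible curve, the function $M(t)=\int x\cdot T\rho\,dx$ satisfies, in the sense of distributions,
\begin{equation}\label{key}
M'=\int v\cdot Tf,\qquad M''\ge R(f)+\int a\cdot Tf.
\end{equation}
\end{theorem}

\begin{proof}
Put $b=\int af\,dv$, so that $\int|b|^2/\rho\,dx\le\int|a|^2f$. From \eqref{control} we only use
\begin{equation}\label{euler}
\p_t\rho+\dv(\rho u)=0,\qquad\p_t(\rho u)+\dv(\Pi+\rho u\otimes u)=b.
\end{equation}
These equations persist if $f$ and $af$ are convolved in $(t,x)$ with a kernel that is smooth and compactly supported in $t$, and Gaussian in $x$. In the first two steps we assume that this has been done. Thus all terms in \eqref{euler} are smooth and $\rho>0$.

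\emph{Step 1: a discrete target.} Let $\sum_{i=1}^lq_i\delta_{y_i}$ be a probability measure with all $q_i>0$, and let $\ve>0$. For $\psi\in\R^l$ with $\psi_1=0$ set
\[
\Phi(x,\psi)=\ve\log\sum_iq_ie^{(x\cdot y_i-\psi_i)/\ve}+\sum_iq_i\psi_i .
\]
This function is jointly convex in $(x,\psi)$, and its derivatives of positive order are bounded. The integral $\int\Phi(x,\psi)\rho_t\,dx$ is smooth in $(t,\psi)$. In $\psi$ it is coercive and has positive definite Hessian. Its minimiser $\psi(t)$ is therefore smooth. Let $M_\ve(t)$ be the minimum value.

Since the $\psi$-gradient of the integral vanishes at $\psi(t)$, the equations \eqref{euler} give $M_\ve'=\int\rho u\cdot\nabla_x\Phi\,dx$ and
\[
M_\ve''=\int\Big\{\tr(\Pi\nabla_x^2\Phi)+\rho\,\nabla_{x,\psi}^2\Phi\big[(u,\psi'),(u,\psi')\big]+b\cdot\nabla_x\Phi\Big\}dx.
\]
The middle term is nonnegative by joint convexity. Hence
\begin{equation}\label{step1}
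M_\ve''\ge\int\big\{\tr(\Pi\nabla_x^2\Phi)+b\cdot\nabla_x\Phi\big\}dx.
\end{equation}

\emph{Step 2: the target $\rho_*$.} Let the discrete measures tend to $\rho_*$ in the quadratic Wasserstein distance, with $\ve\to0$ and $\ve\log l\to0$. Fix $t$. Let $\pi_i(x)$ be the $i$-th term of the sum under the logarithm, divided by that sum. Minimality gives $\int\pi_i\rho\,dx=q_i$. So the weights $\pi_i\rho$ define a coupling $\pi$ of $\rho$ with the discrete measure. For each $i$,
\[
\Phi=x\cdot y_i-\psi_i+\sum_jq_j\psi_j+\ve\log(q_i/\pi_i).
\]
Integrating this against $\pi$, and using that relative entropy is nonnegative, we get $M_\ve\le\int x\cdot y\,d\pi$. Integrating it against any other coupling $\pi'$, and using $\pi_i\le1$, we get $M_\ve\ge\int x\cdot y\,d\pi'-\ve\log l$. Thus $M_\ve\to M$, and by uniqueness $\pi$ converges weakly to the coupling defined by $T$.

It follows that $\nabla_x\Phi=\sum_i\pi_iy_i$ converges weakly to $T$ in $L^2(\rho)$. The convergence is strong, since the squared norm of $\nabla_x\Phi$ is at most $\sum_iq_i|y_i|^2$, which tends to $\int|T|^2\rho\,dx$. Consequently the nonnegative measures $\nabla_x^2\Phi\,dx$ converge vaguely to the distributional Hessian of $\phi$. Because $\Pi$ is continuous and nonnegative,
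\[
\liminf\int\tr(\Pi\nabla_x^2\Phi)\,dx\ge\int\tr(\Pi S)\,dx\ge R(f).
\]
Fatou's lemma and dominated convergence in $t$ now turn \eqref{step1} into the inequality in \eqref{key}. The formula for $M'$ passes to the limit as well.

\emph{Step 3: removing the convolution.} Mark the regularised objects with $\delta$. Along a sequence $\delta\to0$, for a.e.\ $t$, the moments in \eqref{euler} converge in $L^1(dx)$, and so does $|x|^2\rho^\delta$. The optimal couplings then converge weakly, again by uniqueness, and $M^\delta\to M$.

Testing with $\zeta\sqrt\rho$, for $\zeta$ bounded and continuous, shows that $\sqrt{\rho^\delta}\,T^\delta\to\sqrt\rho\,T$ weakly in $L^2(\{\rho>0\})$. All these functions have the same norm in $L^2(\R^n)$, so the convergence is strong there. Hence $T^\delta$, $s^\delta$ and $\Pi^\delta$ converge locally in measure on $\{\rho>0\}$, and $\liminf R(f^\delta)\ge R(f)$.

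By Jensen's inequality, $b^\delta/\sqrt{\rho^\delta}$ is bounded in $L^2(dt\,dx)$, locally in time. It converges locally in measure to $b/\sqrt\rho$ on $\{\rho>0\}$, and hence weakly there. Pairing it with $\sqrt{\rho^\delta}\,T^\delta$ gives $\int b^\delta\cdot T^\delta dx\to\int b\cdot T\,dx$ in distributions. The same argument applies to $\rho^\delta u^\delta$, and \eqref{key} follows.
\end{proof}

\section{The sharp Sobolev inequality}\label{S:sob}

In this section $V=|x|^2/2$. Put
\[
Z(f)=\big(E(f)/E(g)\big)^{1/\nu}\quad\text{if }m\ne1,\qquad Z(f)=e^{(U(f)-U(g))/n}\quad\text{if }m=1.
\]

\begin{theorem}[of Gagliardo-Nirenberg type]\label{T:GN}
Let $m\ge m_*$, and let $f\in\sP$ have $U(f)$, $J(f)$ and $\cD(f)$ finite. Then
\begin{equation}\label{GN}
Z(f)^{2+6\nu}\le\Big(\frac{J(f)}N\Big)^3\,\frac{\cD(f)}N .
\end{equation}
Equality holds if and only if $f=(\lambda_1\lambda_2)^ng(\lambda_1v,\lambda_2(x-x_0))$ for some $\lambda_1,\lambda_2>0$ and $x_0\in\R^n$.
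\end{theorem}

\begin{proof}
The infimum in \eqref{drift} is taken over a closed affine subspace of $L^2(f)$, so it is attained at some $a$. Since $\int|T|^2\rho\,dx=N$, Proposition \ref{P:steady} and \eqref{d2} give
\begin{equation}\label{chain}
\int s\mu^2d\sigma\le R(f)\le-\int a\cdot Tf\le\sqrt{N\cD(f)}.
\end{equation}
Let $m\ne1$. In \eqref{mono} one factor is a weighted geometric mean of the other three. H\"older's inequality for $d\sigma$, together with \eqref{d1} and \eqref{d2}, yields
\[
\Big(\frac{nE(f)}N\Big)^{3+1/\nu}\le\Big(\frac{J(f)}N\Big)^{3/2}\,\frac1N\int s\mu^2d\sigma .
\]
The left side is $Z^{1+3\nu}$. For $m=1$ we have $N=n$, and $d\sigma/n$ is a probability measure. The same bound for $Z$ then follows from Jensen's inequality, since $\Lambda=\frac32\log\mu^{-2}+\log(s\mu^2)$. Combining it with \eqref{chain} proves \eqref{GN}.

The field $a=-x$ is admissible for $g$, so $\cD(g)\le N$, and $g$ gives equality. Passing from $f$ to $(\lambda_1\lambda_2)^nf(\lambda_1v,\lambda_2x)$ multiplies $Z$, $J$ and $\cD$ by
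\[
\lambda_1\lambda_2,\qquad\lambda_1^2(\lambda_1\lambda_2)^{2\nu},\qquad\lambda_1^{-4}\lambda_2^2,
\]
respectively. Both sides of \eqref{GN} scale alike, so all the listed functions give equality.

Conversely, suppose that equality holds. Then $u=0$ by Proposition \ref{P:steady}, and $a=-c\nabla\phi$ with $c>0$ by the last step of \eqref{chain}. Lemma \ref{L:slice}(i) gives $f(\cdot,x)=G_{\rho(x),\mu(x)}$ for a.e.\ $x$ with $\rho(x)>0$.

We claim that $\mu$ is constant. For $m=1$ this is the equality case of Jensen's inequality. For $m_*<m\ne1$, equality in H\"older's inequality makes the four quantities in \eqref{mono} proportional, so $\mu^{2+\nu}$ is constant.

Let $m=m_*$. Write $f=G(x,e)$ with $e=|v|^2/2$, and let $O$ be the interior of the domain of $\phi$. Test the steady equation with $v_i\zeta(x,e)$, where $\zeta\in C_c^\infty(O\times(0,\infty))$, and integrate over spheres in $v$. The result is $\nabla_xG=c\nabla\phi\,\p_eG$ in distributions. In the variables $(x,e+c\phi(x))$, which are locally bi-Lipschitz and range over a convex set, $G$ has zero $x$-gradient. So $G$ is a function of $e+c\phi(x)$ alone. On the other hand, $G(x,\cdot)^{m-1}$ is affine on $(0,\infty)$ with slope $\frac{1-m}m\mu(x)^{-2-\nu}$. The claim follows.

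After a dilation in $v$ we have $\mu=1$. Then $\Pi=p(\rho)I_n$, and the second equation in \eqref{euler} reads $\nabla p(\rho)=\rho a$. Thus
\[
J(f)=nE(f)=n\int p(\rho)\,dx,\qquad\cD(f)=\int\frac{|\nabla p(\rho)|^2}\rho\,dx .
\]
Choose $\ell>0$ so that $\rho$ has the same entropy with exponent $k$ as $\ell^{-n}\rho_*(\cdot/\ell)$. Equality in \eqref{GN} becomes $\cD(f)=N\ell^{-2-2\kappa}$. This is equality in Lemma \ref{L:slice}(i) for the function $\rho$ and the exponent $k\ge1-\frac2{5n}$. Hence $\rho$ is a translate of $\ell^{-n}\rho_*(\cdot/\ell)$, and $f=G_{\rho(x)}(v)$ has the stated form.
\end{proof}

At the endpoint the left side of \eqref{GN} equals one, and we obtain our first main result.

\begin{theorem}[of Sobolev type]\label{T:sob}
Let $q=\frac{6n}{3n-2}$. Let $F\ge0$ be nonzero, with $\int(1+|X|^2)F^q<\infty$ and $\nabla_vF\in L^2$. Then \eqref{sob} holds with the constant \eqref{Sn}. Equality holds if and only if
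\[
F=c\,\big(1+\lambda_1|v|^2+\lambda_2|x-x_0|^2\big)^{-(3n-2)/2},\qquad c,\lambda_1,\lambda_2>0,\quad x_0\in\R^n.
\]
\end{theorem}

\begin{proof}
For $m=m_*$ we have $m-\frac12=\frac1q$. Theorem \ref{T:GN}, applied to $f=F^q/\|F\|_q^q$, gives \eqref{sob} with the constant determined by these extremals.

For $F=(1+|X|^2)^{-(3n-2)/2}$ the optimal field is $a=-x$. Beta integrals give
\[
\|F\|_q^q=\frac{\pi^n\Gamma(2n)}{\Gamma(3n)},\qquad\cD(f)=\int|x|^2f=\frac n{4n-2},\qquad\|\nabla_vF\|_2^2=\frac{n(3n-2)^2}{4n-2}\|F\|_q^q .
\]
Since $\frac1q-\frac12=-\frac1{3n}$, this yields \eqref{Sn}.
\end{proof}

\begin{remark}
(1) For $m=1$, the bound $J^3\cD\le27\big(\frac{J+\cD}4\big)^4$ turns \eqref{GN} into
\[
\int f\log f\le\frac{4n}2\log\Big[\frac{3^{3/4}}{n\sqrt{2\pi e}}\Big(\int|\nabla_v\sqrt f|^2+\frac14\cD(f)\Big)\Big].
\]
This is a logarithmic Sobolev inequality of dimension $4n$. The Gaussians of Theorem \ref{T:GN} with $J=3\cD$ give equality.

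(2) There is a version for the evolution operator. Averaging \eqref{key} over a period of a periodic admissible curve gives the time average of \eqref{chain}. Applying H\"older's or Jensen's inequality in $(t,x)$ then proves \eqref{GN}, with $E$, $U$ and $J$ replaced by their averages and $\cD$ by the average of $\int|a|^2f$.
\end{remark}

\section{Optimal decay of the entropy}\label{S:decay}

We return to a general $V$ as in Section \ref{S:prel}.

\begin{definition}\label{D:sol}
A \emph{solution} of \eqref{kfp} on a time interval is a distributional solution $t\mapsto f_t\in\sP$ with the following properties. It is continuous in $L^1$, its second moment and its entropy are locally bounded, $J$ is locally integrable, and
\begin{equation}\label{ent}
U(f_t)+\gamma\int_{t_0}^t(J-nE)\,d\tau\le U(f_{t_0})\qquad\text{for all }t_0<t.
\end{equation}
Solutions of \eqref{nk} are defined in the same way, with $J$ in place of $\gamma(J-nE)$.
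\end{definition}

Smooth solutions with enough decay satisfy \eqref{ent} with equality. We do not need uniqueness.

\begin{proposition}\label{P:exist}
Every $f_0\in\sP$ with $U(f_0)<\infty$ is the initial value of a solution of \eqref{kfp} on $[0,\infty)$, and of a solution of \eqref{nk}.
\end{proposition}

\begin{proof}
Consider \eqref{kfp}; the other case is simpler. We alternate two steps of duration $h$. The first solves $\p_tf=\gamma\Delta_vf^m$ for each $x$. The second pushes $f$ forward by the Lipschitz flow $\dot v=-\nabla V-\gamma v$, $\dot x=v$, whose Jacobian is the constant $e^{-n\gamma h}$.

We use the classical theory of the first equation \cite{Va1}, \cite{Va2}. It conserves mass, contracts $L^1$ distances and commutes with translations. It decreases integrals of convex functions of $f$, lowers $U$ by at least $\gamma\int J\,dt$, and raises $K$ by $2n\gamma\int E\,dt$. The second step is an $L^1$ isometry. It multiplies the $BV$ norm, and one plus the second moment, by at most $1+Ch$. It raises $U$ by $\gamma nEh+O(h^2)$.

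On bounded time intervals the second moment, $|U|$ and $\int J\,dt$ are thus bounded uniformly in $h$. Approximating $f_0$ by $BV$ functions gives a uniform $L^1$ modulus of continuity in $X$. The equations then give one in $t$, up to an error that vanishes with $h$. So a subsequence converges in $L^1$, locally uniformly in time.

By de la Vall\'ee Poussin's criterion and the moment bound, $f^m$ (or $f\log f$) is uniformly integrable and tight. Hence $E$ and $U$ converge at each time, and the limit solves \eqref{kfp}. Since $J$ is lower semicontinuous, \eqref{ent} holds.
\end{proof}

For a solution of \eqref{kfp} we introduce the relative entropy and its dissipation,
\begin{gather*}
\cH=U(f)-U(g)+\int\big(\tfrac12|v|^2+V\big)(f-g),\\
\cI=\int\Big|v+\frac{\nabla_vf^m}f\Big|^2f=J-2nE+K.
\end{gather*}
We let $w=(\int|x-T|^2\rho\,dx)^{1/2}$ be the Wasserstein distance from $\rho$ to $\rho_*$, and $W=w^2/2$.

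\begin{proposition}\label{P:ode}
In the sense of distributions, $\cH'\le-\gamma\cI$ and
\begin{align}
W''+\gamma W'&\le\tfrac32\cI-\cH-W,\label{o1}\\
W''+\gamma W'&\le\cI-2W.\label{o2}
\end{align}
Moreover $w$ is locally Lipschitz, and $e:=\cH-\frac12(w^2+w'^2)\ge0$ a.e.
\end{proposition}

\begin{proof}
The solution is an admissible curve with $a=-\nabla V-\gamma v-\gamma\nabla_vf^m/f$. The derivative of $\int(\frac12|v|^2+V)f$ is $\gamma(nE-K)$. Together with \eqref{ent} this gives $\cH'\le-\gamma\cI$.

Up to a constant, $W=\frac12\int|x|^2f-M$. Theorem \ref{T:key} therefore gives
\[
W'=\int u\cdot(x-T)\rho\,dx,\qquad W''\le K-R+\int a\cdot(x-T)f.
\]
In particular $w'^2\le\int|u|^2\rho\,dx$. Since $\int\nabla_vf^mdv=0$,
\begin{equation}\label{Wpp}
W''+\gamma W'\le K-R-\int\nabla V(x)\cdot(x-T)\rho\,dx.
\end{equation}
Let $\mathcal V=\int V(\rho-\rho_*)\,dx$, and let $\mathcal G$ be the left side of \eqref{d3}. From $\nabla^2V\ge I_n$ we obtain
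\begin{equation}\label{conv}
\int\nabla V(x)\cdot(x-T)\rho\,dx\ge\mathcal V+W,\qquad\mathcal V\ge\mathcal G+W.
\end{equation}
Also, by \eqref{d1},
\[
\cH=\int\Lambda\,d\sigma+\tfrac12(K-N)+\mathcal V.
\]

We now integrate the three inequalities of Lemma \ref{L:alg} against $d\sigma$ and use Lemma \ref{L:dict}. From \eqref{a1},
\[
\cH\le\tfrac32J-3nE+R+\tfrac12K+\mathcal V=\tfrac32\cI-(K-R-\mathcal V).
\]
With \eqref{Wpp} and \eqref{conv} this gives \eqref{o1}. From \eqref{a2} we get $2nE\le J+R+\mathcal G$. This says that $K-R-\mathcal G\le\cI$, and gives \eqref{o2}. Finally, by \eqref{conv} and \eqref{a3},
\[
\cH-W-\frac12\int|u|^2\rho\,dx\ge\int\Big(\Lambda+\frac12\mu^2+s^{-\kappa-1}-\frac32s^{-\kappa}\Big)d\sigma\ge0.\qedhere
\]
\end{proof}

\begin{theorem}\label{T:decay}
Let $m\ge m_*$ and $\gamma>0$, and let $\omega$ be given by \eqref{omega}. There is a constant $C$, depending only on $\gamma$, such that every solution of \eqref{kfp} on $[0,\infty)$ satisfies
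\begin{equation}\label{decay}
\cH(t)\le Ce^{-\omega t}\cH(0),\qquad t\ge0.
\end{equation}
For every $n$, $m$ and $\gamma$, no larger $\omega$ is possible with a constant independent of $V$ and of the solution. If $\gamma\ge3/\sqrt2$, the rate is attained for $V=|x|^2/2$.
\end{theorem}

\begin{proof}
Since $\cH$ is nonincreasing, it suffices to prove \eqref{decay} for a.e.\ $t$.

Let first $\gamma<3/\sqrt2$, so that $\omega^2<2$. Put
\[
\cL=\cH+\omega W'+\tfrac12\omega^2W=e+\tfrac12(w'+\omega w)^2+\tfrac12\big(1-\tfrac12\omega^2\big)w^2.
\]
This is comparable with $\cH$. By \eqref{o1} and $\gamma=\frac32\omega$,
\[
\cL'\le-\omega(\cH+W+\omega W')\le-\omega\cL,
\]
and \eqref{decay} follows.

Now let $\gamma\ge3/\sqrt2$. Put $r=\omega/2$ and $\beta=1/r$. Then $r+\beta=\gamma$ and $\lambda:=2r/\beta\le1$. Adding $\lambda$ times \eqref{o1} to $1-\lambda$ times \eqref{o2}, and multiplying by $\beta$, we find
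\[
\beta(W''+\gamma W')\le\gamma\cI-2r\cH-2(\beta-r)W.
\]
Consider
\begin{equation}\label{lyap}
\cL=\cH+\beta W'+(\beta^2-1)W=e+\tfrac12(w'+\beta w)^2 .
\end{equation}
Since $\beta^2-1-\beta\gamma=-2=-2r\beta$ and $2(\beta-r)=2r(\beta^2-1)$, we obtain
\begin{equation}\label{lyap2}
\cL'\le-2r\cL .
\end{equation}
As $\cL\le(1+\beta^2)\cH\le(1+\beta^2)\cH(0)$, both $e$ and $(w'+\beta w)^2$ are at most $Ce^{-2rt}\cH(0)$. Because $\beta>r$ and $w^2\le2\cH(0)$, integrating the bound for $w'+\beta w$ gives the same estimate for $w^2$, and then for $w'^2$. This proves \eqref{decay}.

We turn to optimality. Let $z(t)$ solve $\ddot z+\gamma\dot z+\nabla V(z)=0$, and put $\cE=\frac12|\dot z|^2+V(z)$. If $V=|x|^2/2$, then $g(v-\dot z,x-z)$ is a solution with $\cH=\cE$. For $\gamma\ge3/\sqrt2$ we take $z=e^{-rt}z_0$.

For $\gamma<3/\sqrt2$ take $V=\frac12|x|^2+\sqrt{\delta^2+|x|^2}-\delta$, and a trajectory with $\cE(0)=\sqrt\delta$, where $\delta$ is small. Since $\cE$ decreases, $|z|=O(\delta^{1/2})$ and $|\dot z|=O(\delta^{1/4})$. Also $z\cdot\nabla V(z)=V(z)+O(\delta)$. Hence $\mathcal Z=\cE+\frac{2\gamma}3z\cdot\dot z$ satisfies
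\[
\mathcal Z=\cE+O(\delta^{3/4}),\qquad\mathcal Z'=-\tfrac{2\gamma}3\big(\tfrac12|\dot z|^2+z\cdot\nabla V+\gamma z\cdot\dot z\big)=-\tfrac{2\gamma}3\mathcal Z+O(\delta^{3/4}).
\]
So $\cE(t)/\cE(0)\to e^{-2\gamma t/3}$ as $\delta\to0$, for each fixed $t$.

It remains to transfer this to \eqref{kfp}. Fix $\delta$, and use the potential $V_\ve(x)=\ve^{-2}V(\ve x)$, which has the same Hessian bounds as $V$. The corresponding trajectory in phase space is $X_\ve=(\dot z,z)/\ve$. Start a solution from the standard Gaussian centred at $X_\ve(0)$, and let $Y=\int|X-X_\ve(t)|^2f$. Then $Y'\le CY+2\gamma nE$, with $C$ independent of $\ve$. We have $E\le C(1+Y)$ if $m\le1$, while \eqref{ent} bounds $E$ if $m>1$. So $Y$ and $U$ are bounded on bounded time intervals, uniformly in $\ve$. The entropy and the energy of $g$ are bounded as well. Therefore $\ve^2\cH(t)\to\cE(t)$ as $\ve\to0$. A uniform estimate \eqref{decay} with $\omega>2\gamma/3$ would pass to $\cE$, which is impossible.
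\end{proof}

\section{The nonlinear Kolmogorov equation}\label{S:nonlinear}

Let $m_*\le m<1+\frac1n$ with $m\ne1$, and let $V=|x|^2/2$. Define
\[
\alpha=\frac{1-\nu}{2+2\nu}\in(0,1],\qquad\theta=\sqrt{\alpha(\alpha+1)},\qquad r=\frac\alpha\theta,\qquad\beta=\frac{\alpha+1}\theta,\qquad\gamma=r+\beta,
\]
and let $c>0$ solve $c^{2+2\nu}\theta^{3+\nu}\gamma=1$. Then $r\beta=1$. The condition $m\ge m_*$ is equivalent to $\beta\ge2r$, so $\gamma\ge3/\sqrt2$ and $\omega=2r$. For $t>0$ we change variables by
\begin{equation}\label{ss}
\begin{gathered}
\tau=\theta\log t,\qquad x=c\,t^{\alpha+1}\xi,\qquad v=c\,\theta\,t^\alpha(\eta+\beta\xi),\\
f(t,v,x)=(c^2\theta t^{2\alpha+1})^{-n}h(\tau,\eta,\xi).
\end{gathered}
\end{equation}
Free motion becomes $\xi'=\eta$, $\eta'=-\xi-\gamma\eta$. Since $2\alpha+\nu(2\alpha+1)=1$, the coefficient of $\Delta_\eta h^m$ is the constant $\gamma$. Moreover $U(h)=(c^2\theta t^{2\alpha+1})^\nu U(f)$, and this factor has logarithmic derivative $\nu\gamma$ in $\tau$. It follows that $f$ is a solution of \eqref{nk} if and only if $h$ is a solution of \eqref{kfp}, in the sense of Definition \ref{D:sol}. We denote by $\sB_t$ the self-similar solution, which corresponds to $h=g$.

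\begin{theorem}\label{T:rate}
Let $f$ be a solution of \eqref{nk} on $[0,\infty)$. Then
\begin{equation}\label{rate}
\|f_t-\sB_{t+1}\|_1\le C\sqrt{\cH_0}\,(1+t)^{-\alpha},
\end{equation}
where $C=C(n,m)$, and $\cH_0<\infty$ is the relative entropy of $f_0$ in the variables \eqref{ss} at $t=1$. The exponent $\alpha$ is optimal. For $\frac n{n+1}<m<m_*$ the estimate is false.
\end{theorem}

\begin{proof}
Apply \eqref{ss} to $f_{t-1}$, $t\ge1$. Theorem \ref{T:decay} gives $\cH\le Ce^{-2r\tau}\cH_0=Ct^{-2\alpha}\cH_0$.

Let $\Psi(z)=z^m/(m-1)$. We have $\Psi'(g)\ge\mathrm{const}-\frac12|\eta|^2-V$, with equality where $g>0$. Since $m<2$, Taylor's formula gives
\[
\cH\ge\int\big[\Psi(h)-\Psi(g)-\Psi'(g)(h-g)\big]\ge\frac m2\int_{\{h<g\}}g^{m-2}(h-g)^2 .
\]
Now $\|h-g\|_1=2\int_{\{h<g\}}(g-h)$, and $g^{2-m}$ is integrable. The Cauchy-Schwarz inequality yields $\|h-g\|_1\le C\sqrt\cH$, which proves \eqref{rate}.

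The velocity marginal of $\sB_t$ is a fixed profile dilated by $t^\alpha$. For $v_0\ne0$, the solution $\sB_{t+1}(v-v_0,x-(t+1)v_0)$ has the same marginal translated by $v_0$. Its distance from $\sB_{t+1}$ is therefore at least a multiple of $t^{-\alpha}$ for large $t$. Likewise the solution $\sB_{t+2}$ is at distance at least a multiple of $1/t$. For $\frac n{n+1}<m<m_*$ the formulas defining $\sB_t$ still give a solution, and $\alpha>1$. So \eqref{rate} fails in that range.
\end{proof}

The inequality \eqref{lyap2} can also be followed back to the initial time.

\begin{theorem}\label{T:unique}
Let $f$ be a solution of \eqref{nk} on $(0,\infty)$ with $\int|X|^2f_t\to0$ as $t\to0^+$. Then $f_t=\sB_t$.
\end{theorem}

\begin{proof}
The rescaled solution $h$ is defined for all $\tau\in\R$. For it, the functional \eqref{lyap} is
\[
\cL=U(h)+\frac12\int|\eta+\beta\xi|^2h-\beta M'-(\beta^2-1)M+\mathrm{const}.
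\]
Since $K(f_t)'=2nE(f_t)$, the function $K(f_t)$ increases from zero, and $E(f_t)$ is integrable near $t=0$. We also have $\int|x|^2f_t\le t^2K(f_t)$. Thus $\xi$ and $\eta$ have norm $o(t^{-\alpha})$ in $L^2(h)$ as $t\to0$, and by \eqref{key} the same bound holds for $M$ and $M'$. Hence
\[
t^{2\alpha}\cL\le CtE(f_t)+o(1),
\]
and the essential lower limit of the right side at $t=0$ is zero.

By \eqref{lyap2}, the function $t^{2\alpha}\cL=e^{2r\tau}\cL$ is nonincreasing. It is also nonnegative, so it vanishes. Therefore $e=0$ and $w'=-\beta w$. But $w=O(e^{-r\tau})$ as $\tau\to-\infty$, and $\beta>r$, which forces $w=0$. So $\cH=0$, and $h=g$.
\end{proof}

\end{document}
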